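\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\1}{\mathbf{1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\numberwithin{equation}{section}

\title[The SIRS process on random regular graphs]{The endemic phase of the SIRS process on random regular graphs}
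\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the SIRS process with infection rate $\lambda$ and rate of loss of immunity $\alpha$ on a random $(d+1)$-regular graph with $n$ vertices. For every $d\ge4$ and all $\lambda,\alpha>0$, we determine when one infected vertex can make the infection endemic, meaning that a positive fraction of the vertices is infected for a time exponential in $n$. The probability of this event converges to the survival probability of the process on the infinite regular tree, and otherwise the infection disappears in bounded time. The proof uses neither monotonicity nor duality for the SIRS process. We also show that the survival region on the tree is open, and that the transition lies within $O(d^{-3})$ of the value predicted by the pair approximation.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a graph of bounded degree. The \emph{SIRS process} with parameters $\lambda,\alpha>0$ is the Markov process $(\eta_t)_{t\ge0}$ on $\{\sS,\sI,\sR\}^V$ in which the state of a vertex $x$ jumps
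\[
\begin{array}{ll}
\sS\to\sI & \text{at rate } \lambda\,|\{y\sim x:\eta_t(y)=\sI\}|,\\
\sI\to\sR & \text{at rate } 1,\\
\sR\to\sS & \text{at rate } \alpha.
\end{array}
\]
The three states are called \emph{susceptible}, \emph{infected} and \emph{recovered}. A recovered vertex is immune until its immunity wanes. The case $\alpha=0$ is the SIR epidemic, and the case $\alpha=\infty$ is the contact process, for which we refer to \cite{Lig}. We write $I_t$ for the set of infected vertices at time $t$, and $P_G$ for the law of the process. The \emph{extinction time} is
\[
\tau=\inf\{t:I_t=\emptyset\}.
\]

On an infinite graph, the first question is whether $\tau$ can be infinite. Let $\T$ be the $(d+1)$-regular tree, with $d\ge2$. We set
\[
\theta=\theta(\lambda,\alpha)=P_\T[\tau=\infty],
\]
where the process starts from a \emph{single seed}: one vertex is infected and all others are susceptible.

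On a finite graph $\tau$ is finite, and one asks how it grows with the size of the graph. Let $G_n$ be uniformly distributed among the simple $(d+1)$-regular graphs on $\{1,\dots,n\}$, where $n(d+1)$ is even. For the contact process on random regular graphs the question is settled. Mourrat and Valesin \cite{MV} proved that the extinction time is logarithmic in $n$ below the critical rate for survival on $\T$, and exponential in $n$ above it. The supercritical phase was studied independently by Lalley and Su \cite{LS}.

Much less is known when $\alpha$ is finite. The SIRS process is not attractive, since an additional infection leaves behind an immune vertex that may block a later one. Durrett and Neuhauser \cite{DN} constructed a non-trivial stationary measure on $\mathbb Z^2$ when the SIR epidemic is supercritical. Friedrich, G\"obel, Klodt, Krejca and Pappik \cite{FGKKP} proved exponential survival on expanders whose degree tends to infinity, when $\lambda$ times the degree exceeds a constant larger than one. They also showed that survival on a star is only polynomial; see \cite{GKK} for graphs made of several stars. He, Dhara and Mukherjee \cite{HDM} proved that the threshold is zero on power-law graphs. Closest to our setting, Lam and Nguyen \cite{LN} study supercritical behaviour on sparse random graphs. To our knowledge, the exact set of parameters for which the infection becomes endemic has not been identified on any random graph of fixed degree.

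The purpose of this paper is to identify this set on $G_n$. For constants $c,C>0$, consider the event
\[
\cE_n(c,C)=\big\{|I_t|\ge cn\ \text{ for all } t\in[C\log n,\ e^{cn}]\big\}.
\]
We write $\P_n$ for the joint law of $G_n$ and of the process on $G_n$ started from a single seed at vertex $1$. Our main result is the following.

\begin{thm}\label{t:main}
Let $d\ge4$ and $\lambda,\alpha>0$. There exist $c,C>0$ such that the following hold.
\begin{itemize}
\item[(a)] For every $t\ge0$,
\[
\lim_{n\to\infty}\P_n[\tau\le t]=P_\T[\tau\le t],
\qquad\text{and}\qquad
\lim_{n\to\infty}\P_n[\cE_n(c,C)]=\theta(\lambda,\alpha).
\]
\item[(b)] If $\theta(\lambda,\alpha)>0$, then with probability tending to one the graph $G_n$ is such that, for every initial configuration,
\[
P_{G_n}[\cE_n(c,C)]\ge1-Ce^{-c|I_0|}.
\]
\end{itemize}
\end{thm}

Thus a single seed either dies out in bounded time or becomes endemic, and the second outcome has the probability dictated by the tree. No values of $(\lambda,\alpha)$ are excluded. In part (b), the recovered vertices may be placed anywhere. In particular, however slowly immunity wanes, the infection does not fade out in the trough that follows its first wave.

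The proof characterizes survival on $\T$ by a condition involving a finite region of space and time. This has the following consequence, whose counterpart for the contact process is due to Pemantle \cite{Pem} and to Morrow, Schinazi and Zhang \cite{MSZ}.

\begin{thm}\label{t:open}
Let $d\ge4$. The set $\{(\lambda,\alpha)\in(0,\infty)^2:\theta(\lambda,\alpha)>0\}$ is open. In other words, the process on $\T$ dies out at every point of the boundary of the survival region.
\end{thm}

We can also locate the transition. For graphs of degree $d+1$, the non-rigorous pair approximation of Joo and Lebowitz \cite{JL} predicts the threshold
\[
\lambda_*=\Big(d-\frac1{1+\alpha}\Big)^{-1}.
\]
This value lies strictly between $1/d$ and the SIR threshold $1/(d-1)$.

\begin{thm}\label{t:loc}
Let $d\ge2$ and $\alpha>0$.
\begin{itemize}
\item[(a)] If $\lambda<\lambda_*$, then $\theta=0$. Moreover, there exists $C$ such that $P_G[\tau>C\log n]\to0$ as $n\to\infty$, uniformly over graphs $G$ with $n$ vertices and degrees at most $d+1$, and over initial configurations.
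\item[(b)] If $\lambda\ge\min\big\{\frac1{d-1},\ \lambda_*+\frac{17}{(d-1)^3}\big\}$, then $\theta>0$ and the conclusions of Theorem~\ref{t:main} hold.
\end{itemize}
\end{thm}

Three questions are left open. First, for $d=2$ and $d=3$ our proof of Theorem~\ref{t:main} misses an interval of values of $\lambda$ (Remark~\ref{r:small}). Second, we do not prove that $\{\lambda:\theta(\lambda,\alpha)>0\}$ is a half-line. Third, when $\theta=0$ we do not exclude long survival from a macroscopic initial infection. By Theorem~\ref{t:loc}, the last two questions only concern an interval of length $O(d^{-3})$.

\medskip

We now describe the proofs. The scheme for long survival is the one introduced in \cite{MV} for the contact process. Every small set of vertices of $G_n$ is \emph{regenerative}: a fixed fraction of its elements give access to deep, pairwise disjoint trees. The infection multiplies independently in these trees, so the number of infected vertices grows except with exponentially small probability, and this step can be repeated exponentially many times.

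In \cite{MV}, monotonicity allows one to disregard everything that happens outside the trees. Here, the rest of the graph can send infections into a tree at any time, and these may be harmful. We therefore need events, depending only on the randomness inside a tree, that force growth \emph{whatever enters it from above}. If $\lambda\ge1/(d-1)$, the first two infectious periods of each vertex provide such events. If $\lambda$ is smaller and $d\ge4$, the two-point function of the contact process decays exponentially in $\ell^2$. We deduce that an infection sent far down the tree is unlikely ever to meet anything coming from above, even from a permanent source. It then evolves exactly as a single seed on $\T$, and survival can be used with no comparison inequality. A further argument deals with the immune vertices initially present in the trees.

The $\ell^2$ estimate relies on a weight function of Pemantle \cite{Pem}, and our use of it is in the spirit of the triangle condition for the contact process on trees \cite{Wu,Sch}. Building a branching process from the untouched subtrees below newly infected vertices is also classical for the contact process \cite{Pem,MSZ}.

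The remainder of the introduction fixes notation. Section~\ref{s:super} contains the proofs of Theorems~\ref{t:main}, \ref{t:open} and \ref{t:loc}(b), and Section~\ref{s:sub} that of Theorem~\ref{t:loc}(a).

\subsection{Notation for trees and branches.}
Let $\B$ be the infinite tree with a \emph{top} vertex $o^-$ that has a single child $o$, and in which every other vertex has $d$ children. We regard $\B$ as a subtree of $\T$. The \emph{depth} $|x|$ is $-1$ for $o^-$, is $0$ for $o$, and increases by one from parent to child. The subtree of vertices of depth at most $h$ is $\B_h$, and $\B_\infty=\B$.

For $x\ne o^-$, let $\B^x$ consist of the parent of $x$, the vertex $x$ and the descendants of $x$. This is a copy of $\B$, and we fix an isomorphism between the two.

An \emph{$L$-branch at $v$} in a $(d+1)$-regular graph is a subgraph that is a copy of $\B_L$ with top $v$. Only its top and its vertices of depth $L$ can be incident to edges outside the branch.

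\subsection{Graphical construction of the SIRS process.}
We use independent Poisson processes of three kinds: \emph{arrows} at rate $\lambda$ on each oriented edge, \emph{recovery marks} at rate $1$ at each vertex, and \emph{waning marks} at rate $\alpha$ at each vertex. An arrow from an infected vertex to a susceptible one infects the latter. A recovery mark turns $\sI$ into $\sR$, and a waning mark turns $\sR$ into $\sS$. In all other cases nothing happens. We call all these points \emph{marks}. The marks \emph{in} a subgraph are those carried by its vertices and edges.

The arrows and recovery marks also define the contact process $\xi^x_t$ started from $\{x\}$, and we have $I_t\subseteq\bigcup_{x\in I_0}\xi^x_t$. In particular, if $I_0$ is finite, only finitely many vertices are infected in a bounded time interval. On $\T$ we write
\[
p_t(x,y)=P[y\in\xi^x_t].
\]

When at most $j$ vertices are infected, the probability that all of them recover within one time unit without transmitting is bounded below in terms of $j$. Hence, if $I_0$ is finite,
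\begin{equation}\label{e:unb}
\sup_t|I_t|=\infty\quad\text{almost surely on }\{\tau=\infty\}.
\end{equation}

\section{Supercritical regime}\label{s:super}

A \emph{driven process} is an SIRS process on $\B$, built from the marks in $\B$, with one additional rule: at each time of a locally finite set, called the \emph{drive}, the top becomes infected if it is susceptible. The drive avoids the times of the marks but is otherwise arbitrary, and it may depend on the marks. The restriction of a driven process to $\B^x$ is again a driven process. So is the restriction of an SIRS process on $\T$ to any copy of $\B$.

A configuration on $\B$ is \emph{$h$-clear} if $o^-$ and $o$ are the only infected vertices and all other vertices of $\B_h$ are susceptible. We say that $(\lambda,\alpha)$ satisfies the \emph{block condition} if there exist integers $1\le\ell\le h$, a time $T<\infty$, and stopping times $(\sigma_w)_{|w|=\ell}$ for the marks in $\B_h$, with values in $(0,T]\cup\{\infty\}$, such that
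\begin{itemize}
\item[(B1)] if $\sigma_w<\infty$, then every driven process started from an $h$-clear configuration infects $w$ for the first time at time $\sigma_w$;
\item[(B2)] $\sum_{|w|=\ell}P[\sigma_w<\infty]>1$.
\end{itemize}
Property (B1) concerns realizations of the marks and does not involve the rates. The sum in (B2) is continuous in $(\lambda,\alpha)$, since it only involves finitely many Poisson processes during a finite time. So the block condition defines an open set of parameters.

We will verify it in two ways.

\begin{prop}[Explicit blocks]\label{p:explicit}
Let $d\ge2$. The block condition holds under the assumption of Theorem~\ref{t:loc}(b).
\end{prop}

\begin{prop}[Key estimate]\label{p:key}
Let $d\ge4$ and $\lambda\le1/(d-1)$. If $\theta(\lambda,\alpha)>0$, then the block condition holds.
\end{prop}

The block condition forces growth in a branch of any regular graph.

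\begin{prop}[Growth in a branch]\label{p:growth}
Assume the block condition. There exist positive integers $L$ and $T_*$ and a bounded function $Z\ge0$ of the marks in $\B_L$, with $E[Z]\ge16$, having the following property. Let $B$ be an $L$-branch in a $(d+1)$-regular graph, and suppose that the top is the only vertex of $B$ infected at time $0$. Then, almost surely,
\[
\frac1{T_*}\sum_{t=1}^{T_*}|I_t\cap B|\ge Z,
\]
where $Z$ is evaluated at the marks in $B$.
\end{prop}

We say that a finite set of vertices $W$ is \emph{$L$-regenerative} if there are at least $|W|/4$ pairwise vertex-disjoint $L$-branches, each of which meets $W$ exactly in its top. This strengthens the notion used in \cite{MV}, where the trees need not avoid the rest of $W$.

\begin{thm}[Small sets are regenerative]\label{t:regen}
Let $d\ge2$ and $L\ge1$. Every finite subset of $\T$ is $L$-regenerative. There exists $\delta>0$ such that, with probability tending to one, every set of at most $\delta n$ vertices of $G_n$ is $L$-regenerative.
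\end{thm}

We first derive the main results from these four statements, whose proofs occupy the rest of the section.

\begin{proof}[Proof of Theorems~\ref{t:main}, \ref{t:open} and \ref{t:loc}(b)]
We show, for any $d\ge2$, that the block condition implies $\theta>0$ and the conclusions of Theorem~\ref{t:main}. Take $L$, $T_*$ and $Z$ from Proposition~\ref{p:growth}.

\emph{Step 1: doubling.} Suppose that $I_0$ is $L$-regenerative and has $k\ge1$ elements. Choose $k'=\lceil k/4\rceil$ branches as in the definition. The corresponding variables $Z_1,\dots,Z_{k'}$ depend on disjoint sets of marks, so they are independent. By Hoeffding's inequality, their sum is at least $8k'\ge2k$ except with probability $e^{-c_1k}$, for some $c_1>0$. By Proposition~\ref{p:growth},
\begin{equation}\label{e:double}
P\Big[\max_{t\le T_*}|I_t|\ge2k\Big]\ge1-e^{-c_1k}.
\end{equation}
This holds whatever the set of recovered vertices is.

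The jumps of $|I_t|$ have size one, so we can iterate \eqref{e:double} at the successive hitting times of $k,2k,4k,\dots$, as long as the infected sets are regenerative. The probability that some iteration fails is at most
\begin{equation}\label{e:sum}
\sum_{j\ge0}e^{-c_12^jk}\le C_1e^{-c_1k}.
\end{equation}
On $\T$ all finite sets are regenerative, and a single seed reaches any given size with positive probability. Taking $k$ large gives $\theta>0$.

\emph{Step 2: part (b).} Assume that $G_n$ has the property in Theorem~\ref{t:regen}, and let $k_*=\lfloor\delta n\rfloor$. If $1\le|I_0|\le k_*$, then by \eqref{e:sum} the process $|I_t|$ hits $k_*$ before time $T_*(1+\log_2n)$, except with probability $C_1e^{-c_1|I_0|}$. If $|I_0|>k_*$, then $|I_t|$ stays above $k_*$ until it hits $k_*$.

From that hitting time on, we divide time into cycles. A cycle starts when $|I_t|=k_*$, and ends at the first return to $k_*$ after a visit to $2k_*$. We call it \emph{good} if
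\begin{itemize}
\item $2k_*$ is reached within time $T_*$;
\item at least $e^{-T_*}k_*/2$ of the vertices infected at the start have no recovery mark in the next $T_*$ units of time;
\item more than $k_*$ of the vertices infected when $2k_*$ is first reached have no recovery mark in the next half unit of time.
\end{itemize}
By \eqref{e:double} and Hoeffding's inequality (note that $e^{-1/2}>1/2$), each cycle is good with conditional probability at least $1-3e^{-c_2n}$ given its past, for some $c_2>0$. A good cycle lasts at least half a unit of time, and $|I_t|\ge e^{-T_*}k_*/2$ throughout it. A union bound over the first $\lceil2e^{c_2n/2}\rceil$ cycles, together with $|I_0|\le n$, proves part (b).

\emph{Step 3: part (a).} For fixed $r$, the ball of radius $r$ around vertex $1$ in $G_n$ is a tree with probability tending to one. Hence, for fixed $t$, the single-seed processes on $G_n$ and on $\T$ can be coupled to agree until time $t$ with probability tending to one. This gives the first limit in (a). Letting $t\to\infty$, it also gives $\limsup_n\P_n[\cE_n(c,C)]\le\theta$ for any $c,C>0$.

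For the lower bound, fix $j$. By \eqref{e:unb}, there is $t$ such that the process on $\T$ reaches $j$ infected vertices by time $t$ with probability at least $\theta-1/j$. By the coupling, the strong Markov property and part (b),
\[
\liminf_{n\to\infty}\P_n[\cE_n(c,2C)]\ge(\theta-1/j)(1-Ce^{-cj})
\]
for large $j$. We let $j\to\infty$ and replace $C$ by $2C$.

\emph{Conclusion.} Theorem~\ref{t:loc}(b) now follows from Proposition~\ref{p:explicit}. Let $d\ge4$. If $\theta>0$, the block condition holds, by Proposition~\ref{p:explicit} when $\lambda\ge1/(d-1)$ and by Proposition~\ref{p:key} otherwise. If $\theta=0$, Theorem~\ref{t:main} only requires the first paragraph of Step 3, which did not use the block condition. This proves Theorem~\ref{t:main}. It also shows that $\theta>0$ is equivalent to the block condition, which proves Theorem~\ref{t:open}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:regen}]
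Let $K$ be the number of vertices in a ball of radius $L+1$ in $\T$, and let $\gamma=1/(4K)$. We first recall the standard fact that, for some $\delta'>0$ and with probability tending to one,
\begin{equation}\label{e:sparse}
\text{every set $U$ of at most $\delta'n$ vertices spans at most $(1+\gamma)|U|$ edges.}
\end{equation}
It suffices to prove this in the configuration model, which is simple with probability bounded away from zero and is then distributed as $G_n$ \cite{Bol}. Let $|U|=u\le n/4$, and reveal the partners of the half-edges of $U$ one at a time. There are at most $(d+1)u$ steps, and each produces an edge inside $U$ with conditional probability at most $2u/n$. So the expected number of sets of size $u$ violating \eqref{e:sparse} is at most
\[
\Big(\frac{en}{u}\Big)^u2^{(d+1)u}\Big(\frac{2u}{n}\Big)^{(1+\gamma)u}\le\big(C(u/n)^\gamma\big)^u.
\]
If $C(\delta')^\gamma\le1/2$, the sum over $1\le u\le\delta'n$ tends to zero by dominated convergence.

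Now let $W$ be a set of at most $\delta'n/K$ vertices in a graph satisfying \eqref{e:sparse}, or a finite subset of $\T$. Let $U$ be the set of vertices within distance $L+1$ of $W$, so that $|U|\le K|W|$. Let $U_i$ be the components of the graph induced on $U$, and $W_i=W\cap U_i$.

Choose a spanning tree of $U_i$. It leaves out $m_i\le\gamma|U_i|+1$ edges. Replace each of these by two pendant edges, one at each endpoint, ending in new \emph{dummy} vertices. This gives a tree $\Theta_i$. Let $H_i$ be its smallest subtree containing $W_i$ and the $2m_i$ dummies, and let $W_i'$ be the set of vertices of $W_i$ with degree at most $2$ in $H_i$.

If $H_i$ is a single vertex, then $W_i'=W_i$. Otherwise, the number of vertices of degree at least $3$ in $H_i$ is at most the number of leaves minus two, and every leaf is a dummy or belongs to $W_i'$. In both cases,
\[
|W_i|-|W_i'|\le|W_i'|+2\gamma|U_i|.
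\]
Summing over $i$ gives $\sum_i|W_i'|\ge(|W|-2\gamma|U|)/2\ge|W|/4$.

A vertex $v\in W_i'$ has degree $d+1\ge3$ in $\Theta_i$, so it is incident to an edge of $\Theta_i$ that is not in $H_i$. The part of $\Theta_i$ beyond this edge is disjoint from $H_i$, so it contains no dummy and no vertex of $W$. Its vertices within distance $L$ of $v$ have all their neighbours in $U$, and hence have degree $d+1$ in $\Theta_i$. This part therefore provides an $L$-branch at $v$. Different vertices $v$ use different components of $\Theta_i\setminus H_i$, so the branches are disjoint. We take $\delta=\delta'/K$.
\end{proof}

In the next proof, we first wait until the initial immune vertices have become sparse, and then iterate the block condition. The waiting time does not depend on the number of iterations, so its cost is eventually recovered.

\begin{proof}[Proof of Proposition~\ref{p:growth}]
Let $m>1$ be the sum in (B2). Fix $t_0$ such that
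\[
m_0:=m\,(1-e^{-\alpha t_0})^{|\B_h|}>1.
\]
Call a vertex \emph{clean} if it has a waning mark in $[0,t_0]$. Let $s_0$ be the time of the first arrow from $o^-$ to $o$. Let $A$ be the event that $t_0<s_0\le t_0+1$ and that $o^-$ has no recovery mark before $s_0$.

Let $g\ge1$, let $w$ be a vertex of depth $g\ell$, and let $o=w_0,w_1,\dots,w_g=w$ be its ancestors at depths $0,\ell,\dots,g\ell$. If $s_j<\infty$, apply the block condition in $\B^{w_j}$ to the marks after time $s_j$, and let $s_{j+1}-s_j$ be the stopping time attached to $w_{j+1}$. Otherwise set $s_{j+1}=\infty$. We say that $w$ is \emph{successful} if
\begin{itemize}
\item $A$ occurs and $s_g<\infty$;
\item for each $j<g$, the vertex $w_j$ and its descendants in the next $h$ generations are clean;
\item $w$ has no recovery mark in $(s_g,s_g+1]$.
\end{itemize}
Let $Y\le d^{g\ell}$ be the number of successful vertices. Cleanliness is determined by time $t_0$ and is independent of $A$. By the strong Markov property at $s_0,\dots,s_g$,
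\[
E[Y]\ge e^{-1}P[A]\,m_0^{\,g}.
\]
We set $T_*=\lceil t_0+2+gT\rceil$ and fix $g$ so large that $E[Y]\ge17\,T_*$.

Consider a driven process in which $o^-$ is the only infected vertex at time $0$, and let $w$ be successful. We claim that each $w_j$ is infected for the first time at time $s_j$. For $j=0$ this follows from $A$ and the cleanliness of $o$. Suppose it holds for some $j<g$. No descendant of $w_j$ has been infected by time $s_j$, so $w_j$ was infected by its parent. Its descendants in the next $h$ generations are clean, and hence susceptible. The configuration on $\B^{w_j}$ at time $s_j$ is therefore $h$-clear, and (B1) gives the claim for $j+1$. It follows that $w$ is infected at the integer time $\lceil s_g\rceil\in[1,T_*]$. Thus
\begin{equation}\label{e:Y}
\sum_{t=1}^{T_*}|I_t\cap\B_{g\ell}|\ge Y\qquad\text{for every such driven process.}
\end{equation}

It remains to pass to a finite branch. For $L\ge g\ell+h$, let $X$ be the event that some upward path from depth $L$ to depth $g\ell$ carries upward arrows at increasing times in $[0,T_*]$. Then
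\[
P[X]\le d^L\,\frac{(\lambda T_*)^{L-g\ell}}{(L-g\ell)!}\xrightarrow[L\to\infty]{}0.
\]
We fix $L$ such that $d^{g\ell}P[X]\le1$, and set $Z=Y\1_{X^c}/T_*$. This is a function of the marks in $\B_L$, and $E[Z]\ge16$.

Let $B$ be as in the statement. Extend it to a copy of $\B$ by attaching new susceptible vertices, with independent marks, below depth $L$. On this copy, run the driven process that has the same initial state on $B$ as the true process. As its drive, take the times at which the top receives, along an edge outside $B$, an arrow from a vertex infected in the true process.

Let $x\in B$ have depth less than $L$. At the first time the two processes differ at $x$, there must be an arrow to $x$, along an edge of $B$, from a vertex at which they already differ. Tracing back, we obtain a self-avoiding path from depth $L$ to $x$ that carries arrows at increasing times. So outside $X$ the two processes agree on $\B_{g\ell}$ until time $T_*$, and \eqref{e:Y} completes the proof.
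\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:explicit}]
We take $\ell=h=1$. We first define $\sigma_w$ with no time limit. If (B2) holds for these times, it still holds after the values exceeding a large $T$ are replaced by $\infty$.

Let $t_1$ be the first recovery mark at $o$, and $t_2$ the first waning mark at $o$ after $t_1$. Let $\cN$ consist of $o^-$ and of the children of $o$ that receive an arrow from $o$ before $t_1$. Say that $u\in\cN$ is \emph{active} as long as it has had no recovery mark since the first of these arrows (since time $0$, if $u=o^-$). Active vertices are infected, whatever the drive is. Let $t_3$ be the time of the first arrow from $\cN$ to $o$ after $t_2$, and let $D$ be the event that this arrow comes from an active vertex.

For a child $w\in\cN$, let $\sigma_w$ be the time of the first arrow from $o$ to $w$. For a child $w\notin\cN$, let $\sigma_w$ be the time of the first arrow from $o$ to $w$ after $t_3$, provided that $D$ occurs and this arrow precedes the next recovery mark at $o$. Otherwise set $\sigma_w=\infty$.

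The children outside $\cN$ cannot be infected before $o$ is reinfected. So $o$ is susceptible on $[t_2,t_3)$, and on $D$ it is reinfected at time $t_3$. This proves (B1). Moreover,
\begin{equation}\label{e:m}
\sum_{|w|=1}P[\sigma_w<\infty]=\frac{d\lambda}{1+\lambda}\,(1+q),\qquad q:=P[D,\ w\notin\cN]>0.
\end{equation}
This exceeds $1$ if $\lambda\ge1/(d-1)$.

Assume now that $\lambda_*+17(d-1)^{-3}\le\lambda<1/(d-1)$, so that $1\le d\lambda\le2$. Let $J$ be the number of active vertices at time $t_2$. Given the marks up to $t_2$, the event $D$ has probability
\[
\frac{\lambda J}{1+\lambda|\cN|}\ge\lambda J-\lambda^2|\cN|^2.
\]
Adding the contributions of $o^-$ and of the $d-1$ children other than $w$, and using $(d-1)\lambda\ge1-\lambda$, we get
\[
E[J;\,w\notin\cN]=\Big(1+\frac{(d-1)\lambda}{1+2\lambda}\Big)\frac1{2+\lambda}\cdot\frac\alpha{1+\alpha}\ge\frac\alpha{1+\alpha}\,(1-2\lambda).
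\]
Given $t_1$, the variable $|\cN|-1$ is dominated by a Poisson variable of mean $d\lambda t_1$. Hence $E[|\cN|^2]\le1+3d\lambda+2(d\lambda)^2\le15$, and
\[
q\ge\frac{\alpha\lambda}{1+\alpha}-17\lambda^2.
\]
Therefore
\[
d\lambda(1+q)-(1+\lambda)\ge d\lambda+q-1-\lambda\ge\frac{\lambda-\lambda_*}{\lambda_*}-17\lambda^2.
\]
The right side is positive, because $\lambda_*$ and $\lambda$ are smaller than $1/(d-1)$. By \eqref{e:m}, this proves (B2).
\end{proof}

We turn to Proposition~\ref{p:key}. The restriction on $d$ enters only through the next lemma, whose proof is the weight function computation of \cite{Pem}.

\begin{lem}\label{l:l2}
Let $d\ge4$ and $\lambda\le1/(d-1)$. There exist $c,C>0$ such that, for all $t\ge0$, the kernel $p_t$ has norm at most $Ce^{-ct}$ as an operator on $\ell^2(\T)$.
\end{lem}

\begin{proof}
Since $p_t$ increases with $\lambda$, we may take $\lambda=1/(d-1)$. Orient $\T$ so that every vertex $x$ has one parent $x^-$ and $d$ children. Choose $\phi>0$ such that $\phi(x^-)=\sqrt d\,\phi(x)$ for all $x$. For a finite set $A$, let
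\[
S_1(A)=\sum_{x\in A}\phi(x),\qquad S_2(A)=\sum_{x:\ x,\,x^-\in A}\phi(x).
\]
The sum of $\phi(x)$ over the vertices with $x^-\in A$ and $x\notin A$ is $\sqrt dS_1-S_2$. The sum over those with $x\in A$ and $x^-\notin A$ is $S_1-S_2$. An infection across an edge creates at least the infected pair formed by that edge. So the generator $\cL$ of the contact process satisfies
\begin{align*}
\cL S_1&=(2\lambda\sqrt d-1)S_1-\lambda(1+\sqrt d)S_2,\\
\cL S_2&\ge\lambda(1+\sqrt d)S_1-2(1+\lambda)S_2.
\end{align*}
Let $\kappa=\lambda(1+\sqrt d)/(2+2\lambda)<1$ and $f=S_1-\kappa S_2$. Then $(1-\kappa)S_1\le f\le S_1$ and $\cL f\le-cS_1$, where
\begin{equation}\label{e:c}
c=1-2\lambda\sqrt d+\frac{\lambda^2(1+\sqrt d)^2}{2(1+\lambda)}.
\end{equation}
For $\lambda=1/(d-1)$, we have $c=1/24$ if $d=4$ and $c>0.14$ if $d=5$. If $d\ge6$, then $c>0$ because $2\sqrt d<d-1$. By Dynkin's formula, which is justified by domination by a branching random walk,
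\[
\sum_yp_t(x,y)\phi(y)\le(1-\kappa)^{-1}e^{-ct}\phi(x).
\]
The kernel $p_t$ is symmetric and non-negative, so the Schur test gives the result.
\end{proof}

Fix $z\in\B$ with $|z|\ge1$. We build two processes from the same marks.
\begin{itemize}
\item The \emph{family} $\zeta$ is the SIRS process on $\T$ started from a single seed at $z$.
\item The \emph{cloud} $\chi$ is the contact process on $\B$ started from $\{o^-\}$, with $o^-$ kept infected forever. We write $\bar\chi_t=\bigcup_{s\le t}\chi_s$.
\end{itemize}
Their \emph{meeting time} is
\[
\rho=\inf\{t:\zeta_t(x)\ne\sS\text{ for some }x\in\bar\chi_t\}.
\]
Since $o^-\in\bar\chi_t$, the family stays in $\B\setminus\{o^-\}$ before time $\rho$. So the evolution up to $\rho$ is determined by the marks in $\B$, and does not involve the recovery and waning marks at $o^-$.

For $h>|z|$, let $\rho_h$ be the minimum of $\rho$ and of the first time that either process infects a vertex of depth $h$. Then $\rho_h\uparrow\rho=:\rho_\infty$ as $h\to\infty$.

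\begin{lem}[The family ignores the drive]\label{l:compare}
Let $|z|<h\le\infty$. Let $\eta$ be a driven process started from a configuration in which $z$ is infected, the other vertices of $\B_h\setminus\{o^-\}$ are susceptible, and no vertex outside $\B_h$ is infected. If $\zeta$ infects a vertex $w$ for the first time at a time $t<\rho_h$, then so does $\eta$.
\end{lem}

\begin{proof}
We check, mark by mark, that for $t<\rho_h$:
\begin{itemize}
\item[(i)] $\eta_t=\zeta_t$ on $\B_h\setminus\bar\chi_t$, and $\eta$ has infected no vertex outside $\B_h$;
\item[(ii)] every vertex of $\bar\chi_t$ that is infected in $\eta_t$ belongs to $\chi_t$.
\end{itemize}
Recovery marks, waning marks and the drive preserve both properties. Consider an arrow from $x$ to $y$ at a time before $\rho_h$.

If $x$ is in the cloud, then $y$ is in the cloud afterwards, and both properties persist. If $x\in\bar\chi\setminus\chi$, then $x$ is infected neither in $\eta$, by (ii), nor in $\zeta$, so nothing happens.

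If $x\notin\bar\chi$, then by (i) it is infected in both processes or in neither. Suppose it is infected. Then $|x|<h$, so $y\in\B_h$. Also $y\notin\bar\chi$, since otherwise $y$ would be susceptible in $\zeta$ and this arrow would cause the meeting. So the arrow has the same effect in both processes.

Finally, if $\zeta$ infects $w$ at time $t<\rho_h$, then $w\in\B_h\setminus\bar\chi_t$. By (i), $\eta$ and $\zeta$ agree at $w$ throughout $[0,t]$.
\end{proof}

\begin{lem}[The family avoids the cloud]\label{l:avoid}
Let $d\ge4$ and $\lambda\le1/(d-1)$. Then $P[\rho<\infty]\to0$ as $|z|\to\infty$.
\end{lem}

\begin{proof}
Before time $\rho$, no mark acts on both the family and the cloud. Up to and including that time, the pair therefore has the same jump rates as a pair of independent processes. To estimate $P[\rho<\infty]$, we may thus assume that $\zeta$ and $\chi$ are independent.

If they meet at $x$, then with conditional probability at least $e^{-1-\alpha}$ the state $\zeta(x)$ does not change during the next unit of time. The vertex $x$ remains in $\bar\chi$ forever. Hence
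\begin{equation}\label{e:meet}
P[\rho<\infty]\le e^{1+\alpha}\int_0^\infty\sum_xP[\zeta_t(x)\ne\sS]\,P[x\in\bar\chi_t]\,dt.
\end{equation}
A vertex other than $o^-$ is in the cloud only if it is reached from an arrow from $o^-$ to $o$. Thus, for all $s$,
\[
P[x\in\chi_s]\le\psi(x):=\1_{\{x=o^-\}}+\lambda\int_0^\infty p_u(o,x)\,du,
\]
and $\psi\in\ell^2(\T)$ by Lemma~\ref{l:l2}. A vertex that enters the cloud stays there for a unit of time with probability at least $e^{-1}$, so
\[
P[x\in\bar\chi_t]\le e\int_0^{t+1}P[x\in\chi_s]\,ds\le e\,(1+t)\,\psi(x).
\]
For the family, we have $P[\zeta_t(x)=\sI]\le p_t(z,x)$, and consequently
\[
P[\zeta_t(x)=\sR]\le\int_0^te^{-\alpha(t-s)}p_s(z,x)\,ds.
\]
Inserting these bounds in \eqref{e:meet}, we obtain, for a constant $C_\alpha$,
\[
P[\rho<\infty]\le C_\alpha\,(Q\psi)(z),\qquad Q:=\int_0^\infty(1+s)\,p_s\,ds.
\]
By Lemma~\ref{l:l2}, $Q$ is bounded on $\ell^2(\T)$. So $Q\psi$ is square summable, and it tends to zero at infinity.
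\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
By Lemma~\ref{l:avoid}, we can fix $z$ such that $P[\rho<\infty]\le\theta/2$. The event
\[
H=\{\rho=\infty\text{ and $\zeta$ survives}\}
\]
then has probability at least $\theta/2$.

\emph{Step 1: sending the infection to $z$.} Consider the path from $o^-$ to $z$. Let $A_z$ be the event that the following marks occur during $[0,1]$, in this order:
\begin{itemize}
\item one downward arrow on each edge of the path, from top to bottom;
\item one recovery mark at each interior vertex of the path;
\item one waning mark at each interior vertex of the path;
\end{itemize}
and that during $[0,1]$ there is no other recovery mark on the path and no other arrow in $\B$ leaving a vertex of the path. This event has positive probability.

Let $|z|<h\le\infty$. Start a driven process from a configuration in which $o^-$ is infected, $o$ is infected or susceptible, the rest of $\B_h$ is susceptible, and no other vertex is infected. On $A_z$, the top stays infected during $[0,1]$, so the drive has no effect. Only vertices of the path are infected during that time, and the configuration at time $1$ satisfies the assumption of Lemma~\ref{l:compare}.

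Let $H'$ be the event that $A_z$ occurs and that $H$ occurs for the marks after time $1$, and let $p=P[H']>0$. Apply Lemma~\ref{l:compare} with $h=\infty$, together with \eqref{e:unb}. Almost surely on $H'$, every driven process started from a single seed at $o^-$ infects infinitely many vertices.

\emph{Step 2: a surviving family has infinitely many ends.} Let $\mathcal R$ be the set of vertices ever infected by $\zeta$, viewed as a tree rooted at $z$. Call a vertex a \emph{fork} if at least two of its children have infinitely many descendants in $\mathcal R$. Let $\nu_j$ be the first time that $\zeta$ infects a vertex at distance $j$ from $z$, and let $x_j$ be that vertex.

At time $\nu_j$, all descendants of $x_j$ are susceptible. Two children of $x_j$ determine two copies of $\B$ with top $x_j$. The events $H'$ for these copies, computed from the marks after $\nu_j$, involve disjoint sets of marks, except for the common requirement that $x_j$ have no recovery mark for one unit of time. They therefore both occur with probability at least $p^2$. Writing $(\cF_t)$ for the filtration of the marks, we get from Step 1 that
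\[
P[x_j\text{ is a fork}\mid\cF_{\nu_j}]\ge p^2\qquad\text{on }\{\nu_j<\infty\}.
\]

Let $F_i$ be the event that $\mathcal R$ is infinite and has no fork at distance $i$ or more from $z$. On $F_i$, all the $\nu_j$ are finite and $P[F_i\mid\cF_{\nu_j}]\le1-p^2$ for $j\ge i$. Since $\nu_j\to\infty$, L\'evy's zero-one law gives $P[F_i\mid\cF_{\nu_j}]\to\1_{F_i}$ almost surely. Hence $P[F_i]=0$.

So, almost surely on survival, $\mathcal R$ has infinitely many forks, and thus infinitely many ends. On $H$ we have $\mathcal R\subseteq\B$. The number $N_\ell$ of vertices of $\mathcal R\cap\B$ at depth $\ell$ therefore tends to infinity almost surely on $H$.

\emph{Step 3: the block.} By Fatou's lemma, we can fix $\ell>|z|$ such that
\[
P[A_z]\;E[N_\ell;\,\rho=\infty]>1.
\]
For $|w|=\ell$, let $e_w$ be the first time that $\zeta$ infects $w$. By monotone convergence, there are finite $h>\ell$ and $T$ such that
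\[
P[A_z]\sum_{|w|=\ell}P\big[e_w<\min(\rho_h,T-1)\big]>1.
\]
Now compute $e_w$ and $\rho_h$ from the marks after time $1$. Set $\sigma_w=1+e_w$ if $A_z$ occurs and $e_w<\min(\rho_h,T-1)$, and set $\sigma_w=\infty$ otherwise. These are stopping times for the marks in $\B_h$. Property (B2) is the last display, and (B1) follows from Step 1 and Lemma~\ref{l:compare}.
\end{proof}

\begin{rem}\label{r:small}
The proof of Proposition~\ref{p:key} applies whenever the conclusion of Lemma~\ref{l:l2} holds. The constant in \eqref{e:c} is positive for $d=2$, $\lambda=0.56$ and for $d=3$, $\lambda=0.42$, and $\kappa<1$ in both cases. So Theorem~\ref{t:main} also holds for $d=2$ if $\lambda\notin(0.56,1)$, and for $d=3$ if $\lambda\notin(0.42,0.5)$. Inside these intervals, the cloud may be too large for the family to avoid it.
\end{rem}

\section{Subcritical regime}\label{s:sub}

The pair approximation closes the equations for edge densities by guessing the terms that involve three vertices. In the right linear combination these terms all have the same sign, and discarding them gives a rigorous bound. The computation is of the same type as in Lemma~\ref{l:l2}.

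\begin{prop}\label{p:sub}
If $\lambda<\lambda_*$, there exists $\varepsilon>0$ such that, on every graph with degrees at most $d+1$ and for every configuration with $I_0$ finite,
\[
E|I_t|\le\varepsilon^{-1}e^{-\varepsilon t}|I_0|\qquad\text{for all }t\ge0.
\]
\end{prop}

\begin{proof}
Let $n_{\sI\sS}$, $n_{\sI\sI}$ and $n_{\sI\sR}$ be the numbers of edges whose endpoints are in the indicated states. Counting the edges at infected vertices gives
\begin{equation}\label{e:count}
n_{\sI\sS}+2n_{\sI\sI}+n_{\sI\sR}\le(d+1)|I|.
\end{equation}
Let $\cL$ now be the generator of the SIRS process. Ignoring the edges of types $\sI\sI$ and $\sI\sR$ created by an infection across some other edge, we have
\[
\cL|I|=\lambda n_{\sI\sS}-|I|,\qquad
\cL n_{\sI\sI}\ge\lambda n_{\sI\sS}-2n_{\sI\sI},\qquad
\cL n_{\sI\sR}\ge2n_{\sI\sI}-(1+\alpha)n_{\sI\sR}.
\]
Set
\[
\mu=\Big(\frac1\lambda+\frac{2+\alpha}{1+\alpha}\Big)^{-1},\qquad b=\frac\mu{1+\alpha},\qquad a=\mu+b,\qquad\varepsilon=1-(d+1)\mu.
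\]
Then $\lambda(1-a)=\mu$, and $\varepsilon>0$ is equivalent to $\lambda<\lambda_*$. By \eqref{e:count}, the function $f=|I|-a\,n_{\sI\sI}-b\,n_{\sI\sR}$ satisfies
\[
\cL f\le-|I|+\mu\,(n_{\sI\sS}+2n_{\sI\sI}+n_{\sI\sR})\le-\varepsilon|I|.
\]
Since $a\le2\mu$ and $b\le\mu$, inequality \eqref{e:count} also gives $\varepsilon|I|\le f\le|I|$. Hence $\cL f\le-\varepsilon f$, and the result follows from Dynkin's formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loc}(a)]
We have $P_G[\tau>t]\le E|I_t|$. On $\T$, we apply Proposition~\ref{p:sub} and let $t\to\infty$. On a graph with $n$ vertices, we use $|I_0|\le n$ and take $t=2\varepsilon^{-1}\log n$.
\end{proof}

\end{document}
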